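\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\pj}{\mathbf{P}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cC}{{\mathscr C}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Weak Approximation on Calabi-Yau Manifolds]{Weak Approximation
at All Places on Calabi-Yau Manifolds of Kummer Type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $y^2=f(x)$ be an elliptic curve over $\Q$ with rational 2-torsion
and $j\neq 1728$.  We prove that for all large $n$ and all
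$c\in\Q^\times$ the Calabi-Yau manifold $z^2=cf(x_1)\cdots f(x_n)$
satisfies weak approximation, with no place excluded.  It follows that
there are families of Calabi-Yau manifolds with arbitrarily many
parameters in which every member satisfies weak approximation.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A smooth variety $X$ over $\Q$ satisfies {\em weak approximation} if
$X(\Q)$ is dense in $\prod_{v\in S}X(\Q_v)$ for every finite set $S$
of places.  Up to the Brauer-Manin obstruction, this is conjectured by
Colliot-Th\'el\`ene to hold for rationally connected varieties, and by
Skorobogatov for K3 surfaces (see~\cite[Section 2]{Wit}).  The case of
a trivial canonical class is hard to approach, because such a variety
is not covered by rational curves.

The unconditional results that we have found in the literature for
this case are of two kinds.  Density at one place, or at specially
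chosen primes, is known for certain diagonal quartics and Kummer
surfaces (\cite{LMvL}, \cite{SD}, \cite{Pan}; see also~\cite{KNS}).
The Hilbert property, a consequence of weak approximation, is known
for many K3 surfaces and Kummer varieties (\cite{CZ}, \cite{Dem},
\cite{GH}, \cite{GM}).  Neither kind of result gives weak
approximation, even after finitely many places are discarded.

In this paper we prove weak approximation at all places, including
the real place, the prime 2 and the primes of bad reduction, for the
Calabi-Yau manifolds obtained by the Kummer construction from a high
power of an elliptic curve.  The result covers all their quadratic
twists at once.

\subsection{}
\label{subsec:setup}
Let $f\in\Q[x]$ be a monic cubic with three distinct rational roots
which are not in arithmetic progression.  In other words, the curve
$E:y^2=f(x)$ has rational 2-torsion and $j(E)\neq 1728$.  For
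$c\in\Q^\times$ let $U=U_{n,c}$ be the smooth affine variety
\[ z^2=c\,f(x_1)f(x_2)\cdots f(x_n),\qquad z\neq 0. \]
It is an open subset of a twist of $E^n/(\Z/2)^{n-1}$.  By work of
Cynk and Hulek~\cite{CH} it has a smooth projective model $X_{n,c}$
with trivial canonical bundle and with $H^i(\cO)=0$ for $0<i<n$.

\vspace{2mm}
\noindent
{\bf Theorem~\ref{thm:main}.}
{\em There is an integer $n_0$, depending only on $f$, such that
$X_{n,c}$ satisfies weak approximation for every $n\geq n_0$ and every
$c\in\Q^\times$.}
\vspace{2mm}

Since $n_0$ does not depend on $c$, we may let $c$ vary in a family:

\vspace{2mm}
\noindent
{\bf Theorem~\ref{thm:family}.}
{\em Let $n\geq n_0$, and let $h\in\Q[w_1,\ldots,w_r]$ be any non-zero
polynomial.  Then every smooth projective model of
\[ z^2=h(w_1,\ldots,w_r)\,f(x_1)\cdots f(x_n) \]
satisfies weak approximation.}
\vspace{2mm}

These varieties have Calabi-Yau models when $h$ defines a smooth
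hypersurface of degree $2r+2$ in $\pj^r$.  We do not compute $n_0$,
and we obtain no statement about the Kummer surfaces $X_{2,c}$.

\subsection{}
The variety $U$ contains a divisor $\Delta$ which is rational over
$\Q$.  We carry an arbitrary collection of local points to $\Delta$ by
transformations that preserve the closure of $U(\Q)$.  The two main
kinds are multiplication on a quadratic twist of $E$, applied to one
coordinate, and an involution of the Kummer surface of $E\times E$,
applied to two.  For a fixed finite set of places a compactness
argument shows that this can be done once $n$ is large.  The main work
is to find a single $n$ that serves for all the remaining primes
together, and for this we use expansion in $\SL_2(\F_p)$
(\cite{BG}, \cite{Bou}).

Several of the ideas have precedents.  Multiplication on elliptic
curves is the source of $p$-adic density in~\cite{SD} and~\cite{Pan}.
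Raising the order of a point modulo $p$ in stages is the strategy of
Bourgain, Gamburd and Sarnak for the Markoff surface~\cite{BGS}, and a
group-theoretic passage from one prime to several appears in that
setting in~\cite{MP}.  Involutions like ours are classical;
compare~\cite{KK} and the quadrirational maps of~\cite{ABS}.

\vspace{1.5mm}
Section~\ref{sec:moves} introduces the transformations.  We study them
modulo a large prime in Section~\ref{sec:modp}, over $\Q_p$ for large
$p$ in Section~\ref{sec:large}, and at the remaining places in
Section~\ref{sec:small}.  Theorem~\ref{thm:main} is proved in
Section~\ref{sec:proof}, and its consequences are collected in the
last section.

\vspace{1.5mm}
\noindent
\textbf{Conventions.}
After shifting $x$ we write
\[ f(x)=x(x-a)(x-b),\quad 0<b<a,\qquad s=a+b,\quad \lambda=ab. \]
The {\em branch points} are $0,a,b,\infty\in\pj^1$; we identify them
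with $E[2]$.  The twist $dy^2=f(x)$ is denoted by $E_d$.  A value of
$x$ is called {\em torsion} if it is the abscissa of a torsion point
of $E$.  Torsion values have bounded height, so only finitely many are
rational.  By the {\em coordinates} of a point of $U$ we mean
$x_1,\ldots,x_n$.  We write $U(\Q_S)=\prod_{v\in S}U(\Q_v)$.

\section{The moves}
\label{sec:moves}

In this section we define the transformations and the divisor
$\Delta$, and we relate them to the closure of the rational points.

\subsection{}
\label{subsec:sigma}
For a pair $(x,y)$ put
\[ m=xy,\qquad \alpha=m-sx+\lambda,\qquad \beta=m-sy+\lambda, \]
and define
\[ \sigma_0(x,y)=(x',y')=
\left(-\frac{x\beta}{\alpha},\,-\frac{y\alpha}{\beta}\right). \]
Then $x'y'=m$, and
\begin{equation}
\label{eq:mob}
x'=\frac{sm-(m+\lambda)x}{m+\lambda-sx}.
\end{equation}
For fixed $m$ this is a M\"obius transformation of trace zero, so
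$\sigma_0$ is an involution.  Expanding, one finds
\begin{equation}
\label{eq:ids}
\begin{gathered}
x'-a=\frac{(b-x)(m-a^2)}{\alpha},\qquad
x'-b=\frac{(a-x)(m-b^2)}{\alpha},\\
\alpha(x',y')\,\alpha(x,y)=(m-a^2)(m-b^2),
\end{gathered}
\end{equation}
together with the identities obtained by exchanging the roles of $x$
and $y$.  Hence
\[ f(x')f(y')=\rho^2f(x)f(y),\qquad
\rho=\frac{(m-a^2)(m-b^2)}{\alpha\beta}. \]
We say that $\sigma_0$ is {\em defined} at a pair of non-branch points
if $\alpha\beta(m-a^2)(m-b^2)\neq 0$.  It is then defined at the image
as well.  We have $y'=g_y(x)$ and $x'=g_x(y)$, where
\[ g_y=\begin{pmatrix} y(s-y) & -\lambda y\\ y & \lambda-sy
\end{pmatrix},\qquad \det g_y=sf(y). \]

Let $e,e',e''$ be the roots of $f$ in any order.  The same formulas in
the variable $x-e$ define an involution $\sigma_e$.  The role of $s$
is played by $e'+e''-2e$, which is non-zero by~\ref{subsec:setup}.  On
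the diagonal, $\sigma_e(x,x)=(2e-x,2e-x)$.

\subsection{}
\label{subsec:moves}
Let $v$ be a place.  A coordinate $x$ of a point of $U(\Q_v)$ gives a
point $P=(x,1)$ of $E_d(\Q_v)$, where $d=f(x)$.  If $P'=(x',y')$ is a
point of $E_d(\Q_v)$ outside $E[2]$, we get a new point of $U(\Q_v)$
on replacing $x$ by $x'$ and $z$ by $zy'$.  A {\em move} is one of the
following operations, performed at all places simultaneously:
\begin{enumerate}
\item a permutation of the coordinates;
\item an involution $\sigma_e$ on two coordinates, with $z$ multiplied
by the corresponding factor $\rho$;
\item a {\em translation} $\tau_e$ on one coordinate, given by
$P'=P+(e,0)$; explicitly, $\tau_e(x)-e=(e'-e)(e''-e)/(x-e)$;
\item a {\em multiplier} $k\in\Zh^\times$ on one coordinate.  At a
finite place the group $E_d(\Q_v)$ is profinite and we take $P'=kP$.
At the real place we do nothing;
\item a {\em slide} on one coordinate.  At the real place we apply a
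homeomorphism of $\R\setminus\{0,a,b\}$ preserving each of its four
intervals, and keep the sign of $z$.  At the finite places we do
nothing.
\end{enumerate}
Let $\Gamma$ be the free group on the set of moves.  A word in
$\Gamma$ is defined at a point if each of its steps is.  It gives a
homeomorphism between two dense open subsets of each $U(\Q_v)$.  Its
effect on the coordinates does not depend on $z$ or on $c$.

\subsection{}
\label{subsec:open}
Let $S$ be a finite set of primes, and let
$x\in\prod_{p\in S}\Q_p$ have no torsion component.  Then the orbit of
$x$ under the multipliers is open.  Indeed, each $E_d(\Q_p)$ has an
open subgroup isomorphic to $\Z_p$, and for a suitable integer $M$ the
point $MP$ is a non-zero element of this subgroup for every $p\in S$.
As $k$ runs through $\prod_{p\in S}p\Z_p\subset\Zh$, the points
$(1+Mk)P$ fill a neighborhood of $P$.

\begin{lemma}
\label{lem:omega}
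Let $S$ be a finite set of places, and let $\Omega$ be the interior of
the closure of $U(\Q)$ in $U(\Q_S)$.  Then $\Omega$ contains every
rational point with no torsion coordinate.  Every word takes the
points of $\Omega$ at which it is defined to points of $\Omega$.
\end{lemma}

\begin{proof}
Consider a rational point and a non-torsion coordinate of it, with
associated point $P\in E_d(\Q)$.  Every non-zero multiple of $2P$
generates a dense subgroup of the identity component of $E_d(\R)$.  So
given $k\in\Zh^\times$ and a real point $P'$ on the component of $P$,
there are integers $k_j$ with $k_j\ra k$ in $\Zh$ and $k_jP\ra P'$ in
$E_d(\R)$.  Thus multipliers and slides take a rational point with no
torsion coordinate into the closure of $U(\Q)$.  Together
with~\ref{subsec:open} this proves the first statement.

Rational points with no torsion coordinate are dense in $\Omega$, so
multipliers and slides preserve $\Omega$.  The other moves are
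isomorphisms over $\Q$ between open subsets of $U$, and they preserve
$\Omega$ too.
\end{proof}

\subsection{}
\label{subsec:delta}
Let $\Delta\subset U$ be the divisor $x_1+x_2=s$.  On it
\[ f(x_1)f(x_2)=x_1x_2(x_1-a)^2(x_1-b)^2. \]
With $u=z/\bigl(x_2(x_1-a)(x_1-b)\bigr)$ the equation of $U$ becomes
\[ \frac{x_1}{s-x_1}=\frac{u^2}{c\,f(x_3)\cdots f(x_n)}. \]
So $u,x_3,\ldots,x_n$ identify $\Delta$ with an open subset of affine
space.  No coordinate is constant on $\Delta$.  Hence the rational
points of $\Delta$ with no torsion coordinate are dense in
$\Delta(\Q_S)$ for every $S$.

\section{The picture modulo $p$}
\label{sec:modp}

In this section $p$ is a prime which is large in terms of $f$, and
$I=\F_p\setminus\{0,a,b\}$.  Permutations and multipliers act on
tuples of elements of $I$.  We allow $\sigma_e$ whenever it is defined
over $\F_p$.  By~\eqref{eq:ids}, $\sigma_0$ is defined at
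$(x,y)\in I^2$ exactly when $g_y(x)\in I$.  We show that, with a
bounded number of coordinates at our disposal, we can give one of them
any value in $I$.

\subsection{}
We use two results on $\SL_2(\F_p)$, both valid for large $p$.  In
them $gH$ runs through all cosets of proper subgroups.

\vspace{1.5mm}
\noindent
(A) (\cite[Proposition 1]{Bou}.)  {\em Given $\varepsilon>0$ and $r>1$
there is $\delta>0$ with the following property.  Let $A\subset\F_p$
and $G\subset\SL_2(\F_p)$, with $|A|$ sufficiently large,
$|A|<p^{1-\varepsilon}$, $|A|<|G|^r$ and
$|G\cap gH|<|G|^{1-\varepsilon}$.  Then fewer than $|A|^{1-\delta}|G|$
pairs $(x,g)\in A\times G$ satisfy $g(x)\in A$.}

\vspace{1.5mm}
\noindent
(B) (\cite{BG}, in the form of~\cite[Section 2, (15)]{Bou}.)  {\em
Given $\gamma>0$ there is an integer $\ell$ such that, if $\eta$ is a
symmetric probability measure on $\SL_2(\F_p)$ with
$\eta(gH)<p^{-\gamma}$, then $\|\eta^{*\ell}\|_\infty<2p^{-3}$.}

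\begin{lemma}
\label{lem:coset}
For $\xi,\zeta\in\pj^1(\overline{\F}_p)$, at most two $y\in I$ satisfy
$g_y(\xi)=\zeta$.  For every non-empty $B\subset I$ there are
$y_0\in B$ and $G\subset\SL_2(\F_p)$ such that $|G|\geq|B|/2$, each
element of $G$ acts on $\pj^1$ as $g_{y_0}^{-1}g_y$ for some $y\in B$,
and $|G\cap gH|\leq 120$ for every coset of a proper subgroup.
\end{lemma}

\begin{proof}
Write $\xi=(\xi_0:\xi_1)$ and $\zeta=(\zeta_0:\zeta_1)$.  The equation
$g_y(\xi)=\zeta$ reads
\[ \zeta_1y\bigl((y-s)\xi_0+\lambda\xi_1\bigr)+
\zeta_0\bigl(y\xi_0+(\lambda-sy)\xi_1\bigr)=0. \]
If the quadratic and constant coefficients vanish, then $\xi=\zeta=0$
or $\xi=\zeta=\infty$, and in both cases the linear coefficient does
not vanish.  This proves the first statement.

Choose at least half of the elements of $B$ so that $\det g_y$ lies in
a single square class, let $y_0$ be one of them, and scale the
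matrices $g_{y_0}^{-1}g_y$ to have determinant 1.  They are distinct,
because $g_y(0)=\lambda y/(sy-\lambda)$ determines $y$.  By Dickson's
classification, a proper subgroup of order greater than 120 preserves
a set of one or two points of $\pj^1(\overline{\F}_p)$.  By the first
statement its cosets contain at most four of our matrices.
\end{proof}

\subsection{}
For $A,B\subset I$ write $BA=I\cap\{g_y(x):x\in A,\ y\in B\}$.

\begin{lemma}
\label{lem:growth}
There are absolute constants $N$ and $T_0$ with the following
property.  Let $x\in I$, let $B_1,\ldots,B_N\subset I$ have at least
$T\geq T_0$ elements each, and put $A_0=\{x\}$, $A_j=B_jA_{j-1}$.
Then some $A_j$ has at least $\min(T^9,\sqrt p)$ elements.  If
$T\geq p^{1/10}$, then some $A_j$ equals $I$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:coset}, $|A_1|\geq T/2-4\geq T/3$.  Suppose that
$T/3\leq|A|<\min(T^9,\sqrt p)$, that $|B|\geq T$, and that
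$|BA|\leq|A|^{3/2}$.  Take $y_0$ and $G$ as in Lemma~\ref{lem:coset},
and put
\[ A'=\bigl(A\cup g_{y_0}^{-1}(BA)\bigr)\setminus\{\infty\}. \]
Each element of $G$ takes at least $|A|-5$ points of $A$ into $A'$.
For $T_0$ large, (A) applies to $A'$ and $G$ with $\varepsilon=1/5$
and $r=15$, and gives $|A|-5<|A'|^{1-\delta}$.  Therefore
$|BA|\geq|A|^{1+\delta/2}$.  We may assume $\delta<1$, and then this
inequality also holds when $|BA|>|A|^{3/2}$.  A bounded number of such
steps proves the first statement.

Now let $|B|\geq p^{1/10}$.  Let $\mu$ be the uniform measure on $G$,
let $\check\mu$ be its image under inversion, and put
$\eta=\check\mu*\mu$.  Then $\eta(gH)\leq 120/|G|<p^{-1/11}$, so (B)
applies.  Let $\theta$ be an eigenvalue of $\eta$ in a non-trivial
irreducible representation.  It occurs at least $(p-1)/2$ times in the
regular representation, so
\[ \frac{p-1}{2}\,\theta^{2\ell}\leq
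p^3\|\eta^{*\ell}\|_2^2\leq 2. \]
Thus $\theta\leq p^{-\kappa}$ for an absolute $\kappa>0$.  For
non-empty $A\subset I$ the function $\mu*1_A$ on $\pj^1(\F_p)$ has sum
$|A|$, and
\[ \|\mu*1_A\|_2^2\leq\frac{|A|^2}{p+1}+p^{-\kappa}|A|. \]
By the Cauchy-Schwarz inequality its support has at least
$\min(3p/4,\,p^\kappa|A|/4)$ points.  Hence
\[ |BA|\geq\min(2p/3,\,p^{\kappa/2}|A|). \]
The same argument applies to the inverse maps $g_y^{-1}$.  Let
$j=\lceil 2/\kappa\rceil$ and $t\in I$.  Both $A_j$ and the set of
points from which $B_{j+1},\ldots,B_{2j}$ lead to $t$ within $I$ have
at least $2p/3$ elements.  These sets meet, so $t\in A_{2j}$.
\end{proof}

\begin{proposition}
\label{prop:prescribe}
There is an absolute constant $n_1$ such that, for $p$ large in terms
of $f$, every element of $I^{n_1}$ can be moved to one whose first
coordinate is any prescribed element of $I$.
\end{proposition}

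\begin{proof}
Call the size of the orbit of $x\in I$ under the multipliers its {\em
weight}.  If $x$ is the abscissa of a point of order $k$, its weight
is $\varphi(k)/2$.  At most $k^3$ points have order at most $k$, and
$\varphi(k)\gg k^{3/4}$.  So there is an absolute integer $C$ such
that at most $CT^4$ elements of $I$ have weight less than $T$.

To {\em pass} $x$ through $y$ means to apply $\sigma_0$ to the pair
$(x,y)$, to continue with the value $g_y(x)$, and to leave $g_x(y)$
behind.  If $y$ has weight at least $T$, we may first give it any of
$T$ values.  So Lemma~\ref{lem:growth} describes values which can be
obtained by passing a coordinate through a {\em block} of $N$
coordinates of weight at least $T$.  By its last statement, it is
enough to produce a block whose weights are at least $p^{1/10}$.

We shall use the following remark.  Suppose that, without touching a
given block, we can give some other coordinate more than $N(4+2CT^4)$
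values.  Then we can replace the block by one whose weights are at
least $T$.  To see this, pass that coordinate through the members
$y_1,\ldots,y_N$ of the block, using no multipliers.  The value $x$
which reaches $y_j$ is a M\"obius function of the initial value.  At
most 4 values of $x$ make the step undefined.  By
Lemma~\ref{lem:coset}, at most $2CT^4$ leave behind an element
$g_x(y_j)$ of weight less than $T$.  So some initial value succeeds at
every step.

Take $T_0$ so large that $T^9>N(4+2CT^8)$ for $T\geq T_0$.  Suppose we
have a block whose weights are at least $T\geq T_0$, and $N+1$ further
coordinates.  Lemma~\ref{lem:growth} and the remark give a block whose
weights are at least $\min(T^2,p^{1/10})$.  The coordinates of the old
block are now free to be used again.  Repeating this, we reach
$p^{1/10}$ with $2N+1$ coordinates in all.

It remains to find the first block.  By the remark it suffices to find
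one coordinate of weight at least $K=N(4+2CT_0^4)+1$.  Take
$n_1>\max(CK^4,2N)$.  If all the weights are less than $K$, then two
coordinates are equal.  On such a pair $\sigma_0$ and $\sigma_a$ act
by $x\mapsto -x$ and $x\mapsto 2a-x$.  Apply them alternately $2n_1$
times, beginning with either one.

If both sequences ran into a root of $f$, then an alternating word of
length between 2 and $4n_1$ would take a root to a root modulo $p$.
For $p$ large it would do so over $\Q$.  This is impossible: since
$0<b<a$, the roots $0,a,b$ lie in distinct orbits of the infinite
dihedral group, with stabilizers $\{1,\sigma_0\}$, $\{1,\sigma_a\}$
and $\{1\}$.  So one of the two sequences stays in $I$.  It takes at
least $n_1$ distinct values, and one of these has weight at least $K$.
\end{proof}

\section{The large primes}
\label{sec:large}

We now show that at a large prime a general point can be carried to
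$\Delta$, by a word which has no effect at the smaller primes or at
the real place.

\subsection{}
\label{subsec:depth}
Let $p$ be an odd prime at which $a$, $b$ and $a-b$ are units, and let
$v$ be its valuation.  The {\em depth} of a non-branch point
$x\in\Q_p$ is $v(x-e)$ if $x$ reduces to a root $e$, is $-v(x)$ if $x$
reduces to $\infty$, and is 0 otherwise.  It has the parity of
$v(f(x))$.  Translations and multipliers preserve it.

If $v(d)$ is even, then $E_d(\Q_p)$ has a pro-$p$ subgroup whose index
is divisible by 4 and is less than $4p$.  If $v(d)$ is odd, then every
point reduces to a branch point, and there is a pro-$p$ subgroup of
index 4.  In both cases all the prime factors of the index are less
than $p$.  We may therefore fix $p_0\geq 7$, depending only on $f$,
such that for every prime $p>p_0$:
\begin{enumerate}
\item all the numbers $e-e'$ and $e'+e''-2e$ are units at $p$, and
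Proposition~\ref{prop:prescribe} holds;
\item for every prime $q<p$ and every $d\in\Q_q^\times$, the profinite
group $E_d(\Q_q)$ has order prime to $p$.
\end{enumerate}
For the rest of the section we fix $p>p_0$ and assume $n\geq n_1+4$.

\subsection{}
\label{subsec:normal}
Let $\Gamma_p\subset\Gamma$ be the normal subgroup generated by the
multipliers in $\Z_p^\times\subset\Zh^\times$.  By condition (2),
these multipliers act trivially at the primes less than $p$ and at the
real place.  So at each of these places every word of $\Gamma_p$ is
the identity on a dense open set.

For $\xi,\xi'\in U(\Q_p)$ write $\xi\sim\xi'$ if some sequence of
moves and their inverses takes $\xi$ to $\xi'$.  Write
$\xi\approx\xi'$ if there is such a sequence whose product lies in
$\Gamma_p$.  Normality gives the following rule:
\begin{equation}
\label{eq:normal}
\xi\approx\xi'\ \Longrightarrow\ \gamma\xi\approx\gamma\xi'
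\quad\text{for every word $\gamma$ defined at $\xi$ and $\xi'$.}
\end{equation}
In particular, a move which takes one point of a $\approx$-class into
that class preserves the class.

\subsection{}
\label{subsec:orbits}
The multipliers in $\Z_p^\times$ fix the torsion of order prime to $p$
and act on the formal group by scalars.  Using the formal logarithm,
over $\Q_p(\sqrt d)$ if necessary, we obtain their orbits on a
coordinate $x$:
\begin{enumerate}
\item[(O1)] If $x$ has depth 0, its residue disc contains exactly one
torsion value $x_0\in\Q_p$.  The orbit consists of the $x'$ with
$v(x'-x_0)=v(x-x_0)$.
\item[(O2)] If $x$ has positive depth, the orbit consists of the $x'$
with the same reduction and the same depth for which $f(x')/f(x)$ is a
square.  The multiplier $-1\in\Z_p^\times$ fixes $x$ and changes the
sign of $z$.
\end{enumerate}
By the last sentence we may ignore the sign of $z$ when we compare
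points having a coordinate of positive depth.

Call a pair $(x,y)$ {\em adjacent} if $x$ and $y$ have depth 0 and
$0<v(x+y-e'-e'')<\infty$ for two distinct roots $e',e''$.

\begin{lemma}
\label{lem:pair}
Fix all the coordinates but two, say $x$ and $y$, and use only moves
on these two.
\begin{enumerate}
\item All the points of $U(\Q_p)$ with $v(x)=-v(y)>0$ are
$\approx$-equivalent.  If there are any, there is one with $v(x)=1$.
\item A point at which $(x,y)$ is adjacent, or at which $x$ and $y$
have the same positive depth, is $\sim$-equivalent to a point as
in~$(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At these points $f(x)f(y)$ equals $\lambda xy$ up to a square, so
the equation of $U$ fixes the square class of the unit $m=xy$.
By~(O2), the points with $v(x)=1$ form two orbits, distinguished by
the square class of $x$.  We show that any point as in~(1) is
equivalent to points of both.

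By~(O2) applied to $y$, we can give $m$ any value in its square class
without changing $x$.  Choose its residue different from $-\lambda$,
$a^2$ and $b^2$.  Then $(x',y')=\sigma_0(x,y)$ satisfies
\begin{equation}
\label{eq:red}
x'\equiv\frac{sm}{m+\lambda},\qquad y'\equiv\frac{m+\lambda}{s}
\pmod p.
\end{equation}
So $x'$ and $y'$ have depth 0, $\beta(x',y')\equiv 0$, and
$\alpha(x',y')$ is a unit by~\eqref{eq:ids}.

As a function of $m$, the expression~\eqref{eq:mob} is a M\"obius
transformation with integral coefficients and determinant congruent to
$s\lambda$.  So $x'$ runs through its whole residue disc as $m$ does,
and we can arrange that $v(x'-x_0)=1$, with $x_0$ the torsion value in
this disc.  By~(O1) we may replace $x'$ by any $x''$ with
$v(x''-x_0)=1$.  As $x''$ varies,
\[ \beta(x'',y')/p=(y'x''-sy'+\lambda)/p \]
takes $p-1$ values modulo $p$, among them a non-zero square and a
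non-square.  For these two choices the first entry $-x''\beta/\alpha$
of $\sigma_0(x'',y')$ has valuation 1, and it takes both possible
square classes.  The word we have used is a product of multipliers in
$\Z_p^\times$ and of a conjugate of one, so it lies in $\Gamma_p$.

(2) For equal positive depths use translations.  For an adjacent pair
we may suppose, by the symmetry among the roots, that $e'+e''=s$.  Put
$\tilde y=\tau_0(y)=\lambda/y$.  Then
$\beta(x,\tilde y)=\tilde y(x+y-s)$ is non-zero and has positive
valuation.  Also $\alpha(x,\tilde y)\equiv s(\tilde y-x)$ is a unit,
for otherwise $x(s-x)\equiv\lambda$ and $x$ would reduce to a root.
Finally $x\tilde y\not\equiv a^2,b^2$, for otherwise $\beta\equiv 0$
would give $\tilde y\equiv a$ or $b$.  So $\sigma_0$ is defined at
$(x,\tilde y)$, and the image is as in~(1).
\end{proof}

\begin{proposition}
\label{prop:class}
Let $\xi\in U(\Q_p)$ be a point whose first four coordinates have
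depth $1$.  Then the $\sim$-class of $\xi$ is a single
$\approx$-class, and it meets $\Delta(\Q_p)$.
\end{proposition}

\begin{proof}
Let $\cB$ be the set of points whose first four coordinates have depth
1 and whose other coordinates are those of $\xi$.  For $r\in E[2]^4$
let $\cB_r\subset\cB$ be the subset on which the first four
coordinates reduce to $r$.  We first show that $\cB$ lies in one
$\approx$-class.

Conjugate Lemma~\ref{lem:pair}(1) by translations,
using~\eqref{eq:normal}.  It shows that within $\cB_r$ we may change
the square classes of any two of $f(x_1),\ldots,f(x_4)$ at once.  The
class of their product is fixed by the equation of $U$.  So by~(O2)
each $\cB_r$ lies in one $\approx$-class.

Take $r=(0,\infty,r_3,r_4)$.  After adjusting the class of $f(x_3)$,
we can give $m=x_1x_2$ any unit value on $\cB_r$.  If $v(m-a^2)=1$,
then by~\eqref{eq:ids} the involution $\sigma_0$ takes the point into
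$\cB_{(a,a,r_3,r_4)}$.  If $v(\alpha)=1$, it takes the point into
$\cB_{(\infty,0,r_3,r_4)}$.  By~\eqref{eq:normal} these two sets lie
in the same $\approx$-class.  Their indices differ in the first two
entries, by the 2-torsion points $(a,0)$ and $(b,0)$.

By conjugating with translations, we see that the $t\in E[2]^4$ with
$\cB_r\approx\cB_{r+t}$ form a subgroup independent of $r$.  The
preceding argument applies to each root and to each pair of positions.
So this subgroup contains all vectors whose non-zero entries are two
distinct points of order 2.  Such vectors generate $E[2]^4$.  Hence
$\cB$ lies in a single $\approx$-class $\cC$.

Every move on the first four coordinates takes some point of $\cB$
into $\cB$.  For $\sigma_e$, take a point at which both coordinates
concerned reduce to $\infty$; for the other moves any point will do.
By~\ref{subsec:normal}, all these moves preserve $\cC$.

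Let $(u_1,u_2)$ be any pair which is adjacent or has equal positive
depths.  Then $v(f(u_1)f(u_2))$ is even.  So there is a point of
$U(\Q_p)$ whose first two coordinates are $u_1,u_2$, whose next two
have depth 1, and whose remaining coordinates are those of $\xi$.  By
Lemma~\ref{lem:pair} and the last paragraph, it belongs to $\cC$.

Here $u_1$ can be any non-branch point.  This is clear if it has
positive depth.  If it has depth 0, then $a+b-u_1$ has depth 0 unless
$u_1\equiv a+b$, in which case $b-u_1$ has depth 0; adding $p$ gives
an adjacent partner.  Now let $j\geq 5$ and let $u_1$ be the $j$-th
coordinate of $\xi$.  We obtain a point of $\cC$ fixed by the
transposition $(1\,j)$, so this transposition preserves $\cC$.
Therefore all permutations preserve $\cC$, and hence all moves do.
This proves the first statement.

Finally, choose $u$ non-torsion such that $u$ and $s-u$ have depth 0.
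By~(O1) some multiplier takes $u$ to another point $u_1$ of its
residue disc.  The pair $(u_1,s-u)$ is adjacent, so it occurs in
$\cC$.  Undoing the multiplier gives a point of $\cC$ on $\Delta$.
\end{proof}

\begin{proposition}
\label{prop:large}
Every non-empty open subset $W$ of $U(\Q_p)$ meets a $\sim$-class
which is open, is a single $\approx$-class, and meets $\Delta(\Q_p)$.
\end{proposition}

\begin{proof}
Start with any point of $W$.  If two coordinates have positive depth,
use translations and a permutation to arrange that
$v(x)\geq -v(y)>0$.  If equality holds, use~(O2) to ensure that
$m\not\equiv-\lambda,a^2,b^2$; if not, then $m\equiv 0$.  In both
cases $\sigma_0$ is defined and~\eqref{eq:red} holds, so $y'$ has
depth 0.  Repeating this, we reach a point with at least
$n-1\geq n_1+3$ coordinates of depth 0.

A move which is defined modulo $p$ is defined on every lift.  So by
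four applications of Proposition~\ref{prop:prescribe} we reach a point
at which $x_1,\ldots,x_4$ have depth 0 and
$x_1+x_2\equiv x_3+x_4\equiv s$.  After a small change of the starting
point in $W$, both pairs are adjacent and no coordinate is torsion.
By Lemma~\ref{lem:pair} the $\sim$-class of this point contains a
point as in Proposition~\ref{prop:class}.  By~\ref{subsec:open} the
class has an interior point, and therefore it is open.
\end{proof}

\section{The remaining places}
\label{sec:small}

Here we treat a fixed finite set of places $S_0$ containing $\infty$.
No assumption is made on the reduction of $E$, but the number of
coordinates is allowed to depend on $S_0$.

\begin{proposition}
\label{prop:small}
There is an integer $n_2$, depending only on $f$ and $S_0$, such that
for $n\geq n_2$ the points which can be moved into $\Delta(\Q_{S_0})$
are dense in $U(\Q_{S_0})$.
\end{proposition}

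The idea is that among many coordinates two are nearly equal, and that
on the diagonal the moves act through a large group of M\"obius
transformations.  Let $H\subset\PGL_2(\Q)$ be generated by the maps
$x\mapsto 2e-x$ and $\tau_e$, for the three roots $e$.  Put
$K=\prod_{v\in S_0}\pj^1(\Q_v)$, and let $K_f$ be the product over the
finite places of $S_0$.

\begin{lemma}
\label{lem:minimal}
Let $B_f\subset K_f$ be open and non-empty, and let $J$ be
$(a,\infty)$ or $(-\infty,0)$.  Then every orbit of $H$ in $K$ meets
$J\times B_f$.
\end{lemma}

\begin{proof}
We first show that the closure $\overline H$ of $H$ in
$\prod_{p\in S_0}\PGL_2(\Q_p)$ is transitive on $K_f$.  The group $H$
contains the shifts by $2(e-e')$.  So $\overline H$ contains, in each
factor separately, the shifts by $2(e-e')\Z_p$ and their conjugates by
the translations.

Fix $p$, and name the roots so that $v(e'-e)\geq v(e''-e)$.  For $p=2$
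we can make the inequality strict.  In the coordinate
$u=(x-e)/\bigl(2(e''-e)\bigr)$ we have
\[ \tau_e(u)=\frac{\kappa}{u},\qquad \kappa=\frac{e'-e}{4(e''-e)}. \]
So the factor at $p$ contains $u\mapsto u+t$ for $t\in\Z_p$, and
$1/u\mapsto 1/u+t$ for $t\in\kappa^{-1}\Z_p$.  If $v(\kappa)\geq 0$,
the group these generate contains $\SL_2(\Z_p)$, which is transitive
on $\pj^1(\Q_p)$.  The only other case is $p=2$, $v(\kappa)=-1$.  Then
the maps of the second kind take every $u$ with $v(u)<0$ to $\infty$,
and $\tau_e$ takes every other point into the set $v(u)<0$.  Treating
$p=2$ first, we can carry any point of $K_f$ to
$(\infty,\ldots,\infty)$.

Hence $H$ takes any point of $K$ to one whose finite part lies in
$B_f$.  For $M$ sufficiently divisible, the shift by $2aM$ and its
conjugate by $\tau_0$ keep this finite part in $B_f$.  The conjugate
moves the real component away from $\infty$, if necessary.  A large
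shift of the appropriate sign then takes it into $J$.
\end{proof}

\subsection{}
\label{subsec:blowup}
To control nearly equal coordinates close to a branch point we use the
blow-up $Y$ of $\pj^1\times\pj^1$ at the sixteen pairs of branch
points.  It is the quotient by $z\mapsto-z$ of the Kummer surface of
$E\times E$, the minimal model of $z^2=f(x)f(y)$.  Birational
self-maps of a K3 surface are biregular.  So the $\sigma_e$, the
translations of either coordinate and the exchange of the coordinates
generate a group $\Gamma_Y$ of automorphisms of $Y$.

Let $D\subset Y$ be the strict transform of the diagonal.  The maps
$\sigma_e$ and $\tau_e\times\tau_e$ preserve $D$, and they generate
the action of $H$ on it.  Let $F\subset Y$ be the exceptional curve
over $(\infty,\infty)$, with coordinate $r=y/x$.  Each $\sigma_e$
fixes $F$ pointwise.  From~\ref{subsec:sigma}, the second coordinate
of $\psi=\sigma_0\circ(\tau_0\times\mathrm{id})$ is
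\begin{equation}
\label{eq:psi}
\frac{\lambda(2x-s)}{sx-2\lambda}\ \text{ on }D,\qquad
\frac{\lambda(1+r)}{s}\ \text{ on }F.
\end{equation}
The first function is not constant.  The second takes a branch value
only for $r=-1,\,a/b,\,b/a,\,\infty$.

For each prime $p\in S_0$ choose an open subgroup
$Q_p\subset\Q_p^\times$ of finite index containing neither $-1$ nor
$a/b$.  Let $K^\circ\subset K$ be the set of points with no branch
component.  The {\em color} of $x\in K^\circ$ is the list of the
classes of $x_p-e$ in $\Q_p^\times/Q_p$, for all $p$ and $e$.  It is
locally constant and takes finitely many values.

\subsection{}
Call an open set $A\subset K$ {\em attainable} if, for some $N$, a
dense set of $N$-tuples in $K^\circ$ can be moved so that one
coordinate lies in $A$.  The set of such tuples is open.  Using
disjoint groups of coordinates, we can then put as many coordinates as
we wish into $A$.

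Let $\Phi(A)$ be the closure in $Y(\Q_{S_0})$ of the set of pairs of
points of $A\cap K^\circ$ having the same color.  Let $\Phi_0(A)$ be
the part of $\Phi(A)$ which lies over the diagonal of $K\times K$.

\begin{lemma}
\label{lem:attain}
Let $A$ be attainable and let $B\subset K$ be open.  Suppose that each
point of $\Phi_0(A)$ is taken by some element of $\Gamma_Y$ to a point
with second coordinate in $B$.  Then some open set whose closure lies
in $B$ is attainable.
\end{lemma}

\begin{proof}
The set $\Phi_0(A)$ is compact.  So there are an open set $B'$ with
closure in $B$ and finitely many words $\gamma_i$ such that the open
sets
\[ V_i=\{\zeta\in Y(\Q_{S_0}):
\gamma_i\zeta\text{ has second coordinate in }B'\} \]
cover $\Phi_0(A)$.  Fix a metric on $K$.  Since $\Phi(A)$ is compact,
there is $\varepsilon>0$ such that every pair of points of
$A\cap K^\circ$ of the same color and at distance less than
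$\varepsilon$ lies in some $V_i$.  Any sufficiently long list of
points of $A\cap K^\circ$ contains such a pair.  After an arbitrarily
small perturbation, every step of $\gamma_i$ is defined at this pair.
Hence $B'$ is attainable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
List the places of $S_0$ as $v_0=\infty,v_1,\ldots,v_l$.  Let
$K_j\subset K$ be the set of points with no branch component at
$v_0,\ldots,v_j$.  We claim that some open set $A_j$ with closure in
$K_j$ is attainable.  For $j=0$ this is achieved by a slide.

Suppose that $A_j$ has been found, and put $p=v_{j+1}$.  We check the
hypothesis of Lemma~\ref{lem:attain} for $A=A_j$ and $B=K_{j+1}$.  Let
$\zeta\in\Phi_0(A_j)$ lie over $(t,t)$.  Its components at
$v_0,\ldots,v_j$ lie on $D$.  If $t_p$ is not a branch point there is
nothing to do.

Otherwise, translating both coordinates, we may assume that
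$\zeta_p\in F$.  By the definition of the colors, its coordinate $r$
lies in $Q_p\cup\{0,\infty\}$.  Exchanging the two coordinates if
necessary, we have $r\neq\infty$.  By~\eqref{eq:psi}, the second
coordinate of $\psi(\zeta_p)$ is not a branch point.  The automorphism
$\sigma_a\sigma_0$ fixes $\zeta_p$ and acts on $D$ as the shift by
$2a$.  A suitable power of it takes the components at $v_0,\ldots,v_j$
away from the four points of $D$ at which~\eqref{eq:psi} has a branch
value.  Now $\psi$ gives a point with second coordinate in $K_{j+1}$.
This proves the claim.

All the components of a point of $\Phi_0(A_l)$ lie on $D$.  So by
Lemmas~\ref{lem:minimal} and~\ref{lem:attain}, every set $J\times B_f$
as in Lemma~\ref{lem:minimal} is attainable.  Choose a rational number
$t>s$ such that neither $t$ nor $s-t$ is torsion.  Their orbits $B_f$
and $B_f'$ in $K_f$ under the multipliers are open,
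by~\ref{subsec:open}.  So for $n$ large a dense set of points of
$U(\Q_{S_0})$ can be moved to points with
\[ x_1\in(a,\infty)\times B_f,\qquad x_2\in(-\infty,0)\times B_f'. \]
Multipliers and slides then make $x_1=t$ and $x_2=s-t$ at every place
of $S_0$.  The number of coordinates used does not depend on $c$.
\end{proof}

\section{The approximation theorem}
\label{sec:proof}

\subsection{}
We can now put the local results together.

\begin{theorem}
\label{thm:main}
There is an integer $n_0$, depending only on $f$, such that $X_{n,c}$
satisfies weak approximation for every $n\geq n_0$ and every
$c\in\Q^\times$.
\end{theorem}

\begin{proof}
Let $S_0$ consist of $\infty$ and the primes up to $p_0$, and put
$n_0=\max(n_1+4,\,n_2)$.  The local points of a dense open subset of a
smooth variety are dense among all its local points, so it is enough
to treat $U$.  Let $S=S_0\cup\{p_1,\ldots,p_l\}$, with
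$p_0<p_1<\cdots<p_l$.  We must show that the set $\Omega$ of
Lemma~\ref{lem:omega} meets every non-empty open set
\[ W=W_0\times W_1\times\cdots\times W_l,\qquad
W_0\subset U(\Q_{S_0}),\quad W_i\subset U(\Q_{p_i}). \]

By Lemma~\ref{lem:omega} we may replace $W$ by its image under any
word, after shrinking it so that the word is defined.  By
Proposition~\ref{prop:small} we may therefore assume that $W_0$ meets
$\Delta(\Q_{S_0})$.  By Proposition~\ref{prop:large}, each $W_i$ with
$i\geq1$ meets an open $\sim$-class $\cC_i$ which is a single
$\approx$-class and meets $\Delta(\Q_{p_i})$.
By~\ref{subsec:delta}, the open set
\[ W_0\times\cC_1\times\cdots\times\cC_l \]
contains a rational point of $\Delta$ with no torsion coordinate.
This point lies in $\Omega$.

We correct its components one at a time, in increasing order of the
primes.  Suppose that $\Omega$ contains a point of
\[ W_0\times\cdots\times W_{i-1}\times
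\cC_i\times\cdots\times\cC_l. \]
Since $\cC_i$ is a single $\approx$-class, a word
$\gamma\in\Gamma_{p_i}$ takes its component at $p_i$ into $W_i$.  All
the sets involved are open.  So by~\ref{subsec:normal} we may perturb
the other components in such a way that $\gamma$ is defined at each of
them, and fixes those at $S_0$ and at $p_1,\ldots,p_{i-1}$.  The
components at the larger primes remain in their $\sim$-classes.  Thus
$\gamma$ produces a point of $\Omega$ in
\[ W_0\times\cdots\times W_i\times
\cC_{i+1}\times\cdots\times\cC_l. \]
After $l$ steps we have a point of $\Omega\cap W$.
\end{proof}

\subsection{}
The dependence of $n_0$ on $f$ comes only from
Section~\ref{sec:small}.  If we omit the places of $S_0$, the same
proof shows that $X_{n,c}(\Q)$ is dense in
$\prod_{p>p_0}X_{n,c}(\Q_p)$ as soon as $n\geq n_1+4$.  This bound is
absolute.

\section{Families of double covers; consequences of the main theorem}
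\label{sec:conseq}

\subsection{}
Theorem~\ref{thm:main} applies to every rational fiber of a family in
which $c$ varies, and so it passes to the total space.

\begin{theorem}
\label{thm:family}
Let $n\geq n_0$, and let $h\in\Q[w_1,\ldots,w_r]$ be any non-zero
polynomial.  Then every smooth projective model of
\[ z^2=h(w_1,\ldots,w_r)\,f(x_1)\cdots f(x_n) \]
satisfies weak approximation.
\end{theorem}

\begin{proof}
Let $V$ be the open set $z\neq 0$, and let $W\subset V(\Q_S)$ be open
and non-empty.  The projection of $V$ to the space of the $w_i$ is
smooth.  So the image of $W$ is open, and it contains a rational point
$w$.  The fiber over $w$ is $U_{n,h(w)}$, and its local points meet
$W$ in a non-empty open set.  By Theorem~\ref{thm:main} this set
contains a rational point.
\end{proof}

\subsection{}
Suppose that $h$ defines a smooth hypersurface of degree $2r+2$ in
$\pj^r$, and let $Z\ra\pj^r$ be the double cover given by $\sqrt h$.
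The variety of Theorem~\ref{thm:family} is birational to the quotient
of $Z\times E^n$ by the group of even sign changes.
By~\cite[Section 2]{CH} this quotient has a crepant resolution which
is a Calabi-Yau manifold.  The centers blown up in that construction
are defined over $\Q$.

We obtain families of Calabi-Yau manifolds, parametrized by all smooth
hypersurfaces of degree $2r+2$, in which every member over $\Q$
satisfies weak approximation.  Nothing is assumed about the arithmetic
of $Z$.  For example, $Z$ may be a K3 surface of degree 2 and Picard
number 1, or a curve of genus 1 with no rational point.

\subsection{}
Let $X$ be any of the varieties of Theorems~\ref{thm:main}
and~\ref{thm:family}.  By Hensel's lemma, $X(\Q)$ maps onto the
$\F_p$-points of any smooth projective model of $X$ over $\Z_p$, for
every prime $p$ at which such a model exists.  By the theorem of
Colliot-Th\'el\`ene and Ekedahl~\cite[Theorem 3.5.7]{Ser}, the set
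$X(\Q)$ is not thin.  So $X$ has the Hilbert property, as Corvaja and
Zannier~\cite{CZ} predict for simply connected varieties with a dense
set of rational points.

\begin{thebibliography}{99}

\bibitem{ABS}
Adler, V.\ E., Bobenko, A.\ I., Suris, Yu.\ B., Geometry of
Yang-Baxter maps: pencils of conics and quadrirational mappings,
Comm.\ Anal.\ Geom.\ 12 (2004), 967--1007

\bibitem{Bou}
Bourgain, J., A modular Szemer\'edi-Trotter theorem for hyperbolas,
C.\ R.\ Math.\ Acad.\ Sci.\ Paris 350 (2012), 793--796 (also preprint,
{\tt arXiv:1208.4008})

\bibitem{BG}
Bourgain, J., Gamburd, A., Uniform expansion bounds for Cayley graphs
of $\SL_2(\F_p)$, Ann.\ of Math.\ 167 (2008), 625--642

\bibitem{BGS}
Bourgain, J., Gamburd, A., Sarnak, P., Markoff triples and strong
approximation, C.\ R.\ Math.\ Acad.\ Sci.\ Paris 354 (2016), 131--135

\bibitem{CZ}
Corvaja, P., Zannier, U., On the Hilbert property and the fundamental
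group of algebraic varieties, Math.\ Z.\ 286 (2017), 579--602

\bibitem{CH}
Cynk, S., Hulek, K., Higher-dimensional modular Calabi-Yau manifolds,
Canad.\ Math.\ Bull.\ 50 (2007), 486--503 (also preprint,
{\tt math/0509424})

\bibitem{Dem}
Demeio, J.\ L., Elliptic fibrations and Hilbert property,
{\tt arXiv:1808.09808}

\bibitem{GH}
Gvirtz-Chen, D., Huang, Z., Rational curves and the Hilbert property
on Jacobian Kummer varieties, {\tt arXiv:2205.04364}

\bibitem{GM}
Gvirtz-Chen, D., Mezzedimi, G., Non-thin rational points for elliptic
K3 surfaces, preprint (2024)

\bibitem{KK}
Keum, J., Kond\=o, S., The automorphism groups of Kummer surfaces
associated with the product of two elliptic curves, Trans.\ Amer.\
Math.\ Soc.\ 353 (2001), 1469--1487

\bibitem{KNS}
Konstantinou, A., Navone, G., Spencer, H., On the $p$-adic density of
rational points on split Kummer surfaces, preprint,
{\tt arXiv:2612.02165}

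\bibitem{LMvL}
Logan, A., McKinnon, D., van Luijk, R., Density of rational points on
diagonal quartic surfaces, Algebra Number Theory 4 (2010), 1--20

\bibitem{MP}
Meiri, C., Puder, D., The Markoff group of transformations in prime
and composite moduli, Duke Math.\ J.\ 167 (2018), 2679--2720

\bibitem{Pan}
Pannekoek, R., On $p$-adic density of rational points on K3 surfaces,
preprint, {\tt arXiv:1301.7281}

\bibitem{Ser}
Serre, J.-P., {\em Topics in Galois Theory}, second edition,
A K Peters (2008)

\bibitem{SD}
Swinnerton-Dyer, P., Density of rational points on certain surfaces,
Algebra Number Theory 7 (2013), 835--851

\bibitem{Wit}
Wittenberg, O., Rational points and zero-cycles on rationally
connected varieties over number fields, in {\em Algebraic Geometry:
Salt Lake City 2015}, Proc.\ Sympos.\ Pure Math.\ 97.2 (2018) (also
preprint, {\tt arXiv:1604.08543})

\end{thebibliography}

\end{document}
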